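\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\ek}{\mathsf{ek}}
\DeclareMathOperator{\IP}{IP}

\begin{document}

\title{On homomorphic encryption in generic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
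We show that fully homomorphic encryption does not exist in Shoup's generic
group model. If a semantically secure scheme in this model evaluates the inner
product of two separately encrypted vectors in $\{0,1\}^n$, then decrypting the
result takes $\Omega(n/m)$ group operations, where $m$ is the bit length of a
group element, and this order of magnitude is attained. We also obtain a bound
for polynomials of degree $k+1$ in groups with a $k$-linear map, under the
additional assumption that decryption reads the encodings of only boundedly
many of the elements that it computes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main result}

Let $g$ generate a group of prime order $p$ and let $w \in \FF_p$ be a secret
key. The ElGamal encryption of a bit $x$ is the pair $(g^r,g^{wr+x})$, with $r$
random. By multiplying such pairs, anyone can turn encryptions of $n$ bits into
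an encryption of their sum $s$, from which the owner of $w$ recovers $g^s$ with
one exponentiation, however large $n$ is. A scheme which does the same for
every circuit of polynomial size in place of the sum is called {\em fully
homomorphic}. Such schemes were asked for by Rivest, Adleman and Dertouzos
\cite{RAD78} and first constructed, from lattices, by Gentry \cite{Gen09}. It
has remained open whether one can be built from a group in which the
decisional Diffie--Hellman (DDH) problem is hard. We shall see that this cannot
be done by treating the group as a black box, and that the obstruction already
appears for one quadratic polynomial.

All parameters are functions of a security parameter $\lambda$. A quantity is
{\em polynomial} if it is at most $\lambda^{O(1)}$, {\em inverse polynomial} if
it lies between $\lambda^{-O(1)}$ and $1$, and {\em negligible} if it is
$\lambda^{-\omega(1)}$. We write $[d]:=\{1,\ldots,d\}$.

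Let $m$ be polynomial and let $p$ be a prime with $2^\lambda \le p \le 2^m$. A
{\em generic group}, in the sense of Shoup \cite{Sho97}, is a uniformly random
injection $\sigma:\FF_p \to \{0,1\}^m$. The strings $h \in \{0,1\}^m$ are
called {\em labels}, and those in the image of $\sigma$ are {\em valid}. We put
$\log h:=\sigma^{-1}(h)$ if $h$ is valid, and $\log h:=\bot$ otherwise. A {\em
group operation} is an oracle query of one of the forms
\[ a \mapsto \sigma(a), \qquad
(a,h,a',h') \mapsto \sigma(a \log h + a' \log h') \qquad (a,a' \in \FF_p). \]
If some arguments are invalid, then the answer says which ones. Labels are
ordinary strings, and algorithms may compute with them in any way. We also
consider {\em forward lookups} $a \mapsto \sigma(a)$ and {\em inverse lookups}
$h \mapsto \log h$. Lookups are more powerful than group operations, each of
which can be carried out with at most three lookups.

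Let $n$ and $d \ge 2$ be polynomial and let $f$ be a function on
$(\{0,1\}^n)^d$. A {\em scheme for $f$} consists of four randomised oracle
algorithms. The first, $\Gen$, produces a secret key $\sk$ and an evaluation
key $\ek$. For $j \in [d]$ and $x_j \in \{0,1\}^n$, the algorithm
$\Enc(\sk,j,x_j)$ produces a ciphertext $c_j$. Then
$\Eval(\ek,c_1,\ldots,c_d)$ produces a ciphertext $c$, and $\Dec(\sk,c)$
produces a guess for $f(x_1,\ldots,x_d)$. The algorithm $\Eval$ uses group
operations, while the other three are allowed arbitrary lookups. The numbers of
random bits, queries and output bits are polynomial, and all four algorithms
may depend on $f$ and $n$.

The {\em accuracy} of the scheme for a distribution $\mu$ is the probability
that the guess is right when $(x_1,\ldots,x_d)$ is drawn from $\mu$. The scheme
is {\em secure} if, for any two lists of plaintexts of the same polynomial
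length and with the same positions $j$, an adversary who receives $\ek$ and
independent encryptions of the members of one list, and who makes polynomially
many group operations, has negligible advantage in telling which list was used.
As usual in this model, probabilities include the choice of $\sigma$, and the
adversary is non-uniform and is charged only for its queries.

The function that we use is the generalised inner product
\[ \IP_d(x_1,\ldots,x_d):=\sum_{i=1}^n x_{1,i} \cdots x_{d,i} \ \in \ZZ/t\ZZ, \]
where the modulus $t \ge 2$ is arbitrary.

\begin{thm} \label{thm:Main}
Suppose that a secure scheme for $\IP_2$ in a generic group has accuracy at
least $2/3$ for the uniform distribution, and that $\Dec$ makes at most $q$
lookups. Then for all sufficiently large $\lambda$ we have
\[ q \ge \frac{n-32}{80m}. \]
In particular, there is no fully homomorphic encryption scheme in the generic
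group model.
\end{thm}

To obtain the last sentence, recall that a fully homomorphic scheme is required
to be {\em compact}: an evaluated bit is decrypted in time bounded by a fixed
polynomial in $\lambda$, whatever the circuit. Encrypting vectors bit by bit,
and including the public key, if there is one, in both $\sk$ and $\ek$, we get
a secure scheme for $\IP_2$ with $t=2$ in which $q$ does not depend on $n$.
This is impossible when $n$ is a large enough power of $\lambda$. Since $\IP_2$
has circuits of depth $O(\log n)$, the same argument excludes levelled schemes,
in which the cost of decryption may be polynomial in the depth. The bound is
sharp for $t=2$ up to a constant factor; see Remark~\ref{rem:Sharp}.

The reason for the theorem is easiest to see for ElGamal ciphertexts. Fix the
key, the exponents $r$ and all the labels that the evaluator has seen. The
plaintexts $x_1,x_2$ are then still undetermined, because we can change them by
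changing the logarithms behind the labels. Every element computed by the
evaluator has a logarithm of the form $A(x_1)+B(x_2)$. Two players who hold
$x_1$ and $x_2$ can find $q$ such logarithms by exchanging $2qm$ bits, whereas
the inner product needs $\Omega(n)$ bits of communication.

For a general scheme there are two obstacles. First, the evaluator may notice
that some of its elements are equal, so that fixing its view may create
dependencies between the data behind $c_1$ and the data behind $c_2$. We remove
these by applying security to an adversary who evaluates many combinations of
many ciphertexts. Secondly, the decryptor may recompute an element that the
evaluator has computed, and read its label. The players must then find out
which of the evaluator's elements this is, and there may be far more than $n$
candidates. We reduce this search to the problem of intersecting a clique with
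an independent set. The outcome is a statement about arbitrary functions. In
it, the output of a protocol is a function of its transcript.

\begin{thm} \label{thm:Protocol}
Let $f$ be a function on $\{0,1\}^n \times \{0,1\}^n$ and let
$\mu=\mu_1 \times \mu_2$ be a product distribution. Suppose that a secure
scheme for $f$ in a generic group has accuracy $\alpha$ for $\mu$, and that
$\Dec$ makes at most $q$ lookups. Let $\eps$ be inverse polynomial. Then for
all sufficiently large $\lambda$ there is a deterministic two-party protocol
which exchanges at most $5qm$ bits and computes $f$ with probability at least
$\alpha-\eps$ under $\mu$.
\end{thm}

For instance, by the lower bound for disjointness under a product distribution
in \cite{BFS86}, a scheme that evaluates the formula
$\bigvee_i (x_{1,i} \wedge x_{2,i})$ with negligible error needs
$q=\Omega(\sqrt{n}/m)$.

With a bilinear map, quadratic polynomials can be evaluated \cite{BGN05,Fre10},
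so it is natural to ask what happens one degree higher. Let $k$ be polynomial.
A {\em generic $k$-linear group} consists of at most $2^m$ independent generic
groups $\sigma_v$ of order $p$, each with a degree $\deg v \in [k]$. Labels
carry the name $v$ of their group. Besides the operations within each group,
there are operations
\[ (h_1,\ldots,h_s) \mapsto \sigma_v(\log h_1 \cdots \log h_s)
\qquad (h_i \text{ a label of the group } u_i) \]
for some prescribed tuples $(u_1,\ldots,u_s;v)$ with
$\sum_i \deg u_i \le \deg v$. For $k=2$ this covers both symmetric and
asymmetric pairings. Lookups, schemes and security are defined as before.

\begin{thm} \label{thm:Multilinear}
Suppose that a secure scheme for $\IP_{k+1}$ in a generic $k$-linear group has
accuracy at least $2/3$ for the uniform distribution, and that $\Dec$ makes at
most $q$ lookups, of which $O(1)$ are forward lookups. Then for all
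sufficiently large $\lambda$ we have
\[ q \ge \frac{4^{-k-1}n-2}{(k+2)m}. \]
\end{thm}

A decryption algorithm which uses the elements that it computes only in further
operations and in equality tests needs no forward lookups at all: it can look
up the logarithms of its inputs and calculate in $\FF_p$. This is how every
algorithm behaves in Maurer's version of the model \cite{Mau05}. For
$k=O(\log \lambda)$, Theorem~\ref{thm:Multilinear} therefore excludes fully
homomorphic schemes that decrypt in this way, even if $\Dec$ also reads
boundedly many new labels and the other algorithms use labels freely. Our
search argument is specific to two players, and we have not been able to answer
the following question.

\begin{que}
For $k \ge 2$, does a bound as in Theorem~\ref{thm:Multilinear} hold without
the restriction on forward lookups?
\end{que}

\subsection{Relations to the literature}

Several constructions from groups without pairings go beyond linear functions,
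each at a price. The scheme of Ishai and Paskin \cite{IP07}, which can be based
on DDH by \cite{DGI19}, evaluates branching programs, but its ciphertexts grow
with the length of the program. Catalano and Fiore \cite{CF15} evaluate
quadratic polynomials, with ciphertexts that grow with the number of products;
in the variant of \cite{BCF17} it is the decryption time that grows. Boyle,
Gilboa and Ishai \cite{BGI16} use two evaluators who do not collude. The
techniques of \cite{BGI16,DGI19} rely on two parties computing the same element
and reading its label, which is why it matters that Theorem~\ref{thm:Main}
allows this. Corrigan-Gibbs, Henzinger, Kalai and Vaikuntanathan \cite{CHKV25}
evaluate polynomials of bounded degree by combining DDH with the sparse LPN
assumption. Our results say nothing about schemes that rest on such a second
assumption, or about schemes that use the circuit of the group law, as
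\cite{DG17} does for identity-based encryption.

Earlier negative results on homomorphic encryption concern deterministic
schemes over fields \cite{BL96}, schemes with a learnable decryption function
\cite{Bra13}, or quantum attacks \cite{AGKP14}. The closest results in generic
groups are the impossibility of identity-based encryption
\cite{PRV12,SGS21,Zha22} and of virtual black-box obfuscation \cite{MMN16}, and
the lower bounds of Dujmovic and Hajiabadi \cite{DH24} on the number of group
operations in private information retrieval. In the other direction, Hair and
Sahai \cite{HS26} have recently obtained witness encryption from generic
groups. We know of no earlier result that excludes fully homomorphic encryption
in either Shoup's or Maurer's model. Zhandry \cite{Zha22} compares the two
models, and shows that Shoup's admits more constructions.

Our proofs use several known tools. Reducing correlations by conditioning on a
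few random variables goes back to Montanari \cite{Mon08} and to Raghavendra and
Tan \cite{RT12}. Capturing shared queries by repeated sampling is an idea of
Impagliazzo and Rudich \cite{IR89}, and treating unknown logarithms as
indeterminates is Shoup's method \cite{Sho97}. From communication complexity we
take the protocol of Yannakakis \cite{Yan91} for cliques and independent sets,
the observation of H{\aa}stad and Goldmann \cite{HG91} that $k+1$ players can
split a polynomial of degree $k$ among themselves, and the discrepancy bound of
Babai, Nisan and Szegedy \cite{BNS92}.

\subsection{Organisation of this paper}

Sections~\ref{sec:Decoupling} and~\ref{sec:Simulation} apply to generic
$k$-linear groups, a single generic group being the case $k=1$. The first
contains the only use of security in the lower bounds, and the second removes
the oracle from the decryption algorithm. Theorem~\ref{thm:Protocol} is proved
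in Section~\ref{sec:Search}, Theorem~\ref{thm:Main} in
Section~\ref{sec:Discrepancy}, and Theorem~\ref{thm:Multilinear} in
Section~\ref{sec:Multilinear}.

\section{Decoupling the arguments}
\label{sec:Decoupling}

Fix a secure scheme for $f$ and a distribution
$\mu=\mu_1 \times \cdots \times \mu_d$. An {\em entry} is a pair $(h,a)$, where
$h$ is a label and $a \in \FF_p \cup \{\bot\}$, and a {\em table} is a set of
entries. Every lookup, forward or inverse, reveals one entry $(h,\log h)$. The
{\em distance} between two random variables is the total variation distance
between their laws. Entropy $\HH$ and mutual information $\II$ are measured in
bits.

For a polynomial $S$, the {\em basic experiment} runs as follows.
\begin{enumerate}
\item Sample the groups and run $\Gen$. For each $j \in [d]$, run
$\Enc(\sk,j,\cdot)$ on $S$ independent samples from $\mu_j$ and discard the
ciphertexts. Let $T_0$ be the table of all entries revealed so far, and put
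$K:=(\sk,T_0)$.
\item Draw $X=(X_1,\ldots,X_d)$ from $\mu$ and run $\Enc(\sk,j,X_j)$ for each
$j$. Let $T_j$ be the table of entries looked up by the $j$-th of these runs.
Put $U_j:=(X_j,T_j)$ and $U:=(U_1,\ldots,U_d)$.
\item Run $\Eval$ on the $d$ ciphertexts. Let $V$ be its {\em view}, which
consists of its input, its random bits and the answers to its queries.
\end{enumerate}
The discarded encryptions will be needed in Lemma~\ref{lm:Shared}. The next
proposition says that, once $K$ and $V$ are fixed, the plaintexts are still
essentially free, and each table may be regarded as a function of its own
plaintext.

\begin{prop} \label{prop:Decoupling}
Let $\eps$ be inverse polynomial and let $\lambda$ be sufficiently large. There
are random maps $\phi_1,\ldots,\phi_d$ from $\{0,1\}^n$ to tables, jointly
distributed with $(K,V)$, with the following property. If $X'$ is drawn from
$\mu$ independently of $(K,V,\phi_1,\ldots,\phi_d)$, and
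$U'_j:=(X'_j,\phi_j(X'_j))$, then $(K,V,U')$ is at distance at most $\eps$ from
$(K,V,U)$.
\end{prop}

\begin{proof}
Let $b$ be a polynomial such that $K$ and each $U_j$ take at most $2^b$ values.
Choose polynomial integers $A$, $M$ and $R$, in this order, such that each of
\begin{equation} \label{eq:Parameters}
\frac{d^2b}{A}, \qquad \frac{2+(dA+1)b}{M}, \qquad \frac{(dM+1)b}{R}
\end{equation}
is at most $\eps^2/3$.

We embed the basic experiment in a larger one. Carry out step (1). Then, for
each $(j,i) \in [d] \times [M]$, encrypt in position $j$ an independent sample
$X_{j,i}$ from $\mu_j$, and let $U_{j,i}$ consist of $X_{j,i}$ and the table of
this encryption. Denote the two families by $\bX$ and $\bU$, and for
$I \in [M]^d$ put $U_I:=(U_{1,I_1},\ldots,U_{d,I_d})$. For $s=1,\ldots,R$,
choose $I^s \in [M]^d$ uniformly and independently, and run $\Eval$ with fresh
random bits on the ciphertexts selected by $I^s$. Let $V^s$ be the view of this
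run, and put $W^s:=(I^1,V^1,\ldots,I^s,V^s)$.

An adversary who has $\ek$ and the $dM$ ciphertexts can produce $W^R$ with
polynomially many group operations, and can then apply any test to it. By
security, the law of $W^R$ given any value of $\bX$ is within a negligible
distance $\delta$ of its law when all plaintexts are zero. We can hence couple
$(\bX,W^R)$ with a variable $W'$ which is independent of $\bX$, in such a way
that the indicator $E$ of the event $W^R \ne W'$ has mean at most $\delta$.
For large $\lambda$ this gives
\begin{equation} \label{eq:Security}
\II(\bX;W^R) \le \II(\bX;W')+\HH(E)+\II(\bX;W^R \mid W',E)
\le 1+\delta dMn \le 2.
\end{equation}

Let $J^1,\ldots,J^A$ be further independent uniform elements of $[M]^d$, and
put
\[ Z_{a,s}:=(K,W^s,J^1,U_{J^1},\ldots,J^a,U_{J^a}). \]
For $0 \le a<A$ and $0 \le s<R$ we abbreviate $Z:=Z_{a,s}$, $I:=I^{s+1}$,
$V:=V^{s+1}$ and $U:=U_I$, with components $U_j=(X_j,T_j)$. Then $(K,V,U)$ has
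the same law as in the basic experiment, and $I$ is independent of $(Z,\bU)$.
We shall bound the averages over $(a,s)$ of
\begin{align*}
\Delta_1&:=\sum_{j=1}^d \II(U_j;U_1,\ldots,U_{j-1} \mid Z,I),\\
\Delta_2&:=\sum_{j=1}^d \II(X_j;Z,I),\\
\Delta_3&:=\II(U;V \mid Z,I)
\end{align*}
by the three numbers in \eqref{eq:Parameters}.

For $\Delta_1$, fix $s$ and put $\eta_a:=\HH(U_I \mid Z_{a,s},I) \in [0,db]$.
With $J:=J^{a+1}$ we have, for every $j$,
\[ \eta_a-\eta_{a+1}=\II(U_I;U_J \mid Z,I,J)
\ge \II(U_{j,I_j};U_{1,J_1},\ldots,U_{j-1,J_{j-1}} \mid Z,I,J). \]
The right-hand side equals the $j$-th term of $\Delta_1$, since both are the
average of $\II(U_{j,i_j};U_{1,i_1},\ldots,U_{j-1,i_{j-1}} \mid Z)$ over
$(i_1,\ldots,i_j) \in [M]^j$. Thus $\Delta_1 \le d(\eta_a-\eta_{a+1})$, and the
average of this over $a$ is at most $d^2b/A$.

For $\Delta_2$, note that $X_j$ is independent of $I$ and that the $X_{j,i}$
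are independent of each other. Therefore
\[ \Delta_2=\frac1M \sum_{j,i} \II(X_{j,i};Z) \le \frac{\II(\bX;Z)}{M}
\le \frac{\II(\bX;W^R)+(dA+1)b}{M}, \]
where the last step holds because $J^1,\ldots,J^a$ are independent of
$(\bX,W^R)$, and $(K,U_{J^1},\ldots,U_{J^a})$ has entropy at most $(dA+1)b$.
Now apply \eqref{eq:Security}.

For $\Delta_3$, observe that $(K,U_{J^1},\ldots,U_{J^a},U_I)$ is a function of
$(K,\bU)$ once the indices are given. The chain rule and the independence of
$J^1,\ldots,J^a$ yield
\[ \Delta_3 \le \II(K,\bU;V^{s+1} \mid W^s,I^{s+1})
\le \II(K,\bU;W^{s+1})-\II(K,\bU;W^s). \]
The sum of these differences over $s$ is at most $\HH(K,\bU) \le (dM+1)b$.

We may thus fix $(a,s)$ with $\Delta_1+\Delta_2+\Delta_3 \le \eps^2$. Given
$(Z,I,V)$, draw each $\phi_j(x)$ independently from the law of $T_j$
conditional on $Z$, $I$ and $X_j=x$; if this condition has probability zero,
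take the empty table. The relative entropy of $(Z,I,V,U)$ with respect to
$(Z,I,V,U')$ is
\[ \EE \log_2 \frac{\PP(U \mid Z,I,V)}
{\prod_j \mu_j(X_j)\, \PP(T_j \mid Z,I,X_j)}. \]
The fraction factorises as
\[ \frac{\PP(U \mid Z,I)}{\prod_j \PP(U_j \mid Z,I)} \cdot
\prod_j \frac{\PP(X_j \mid Z,I)}{\mu_j(X_j)} \cdot
\frac{\PP(U \mid Z,I,V)}{\PP(U \mid Z,I)}, \]
so the relative entropy equals $\Delta_1+\Delta_2+\Delta_3$. By Pinsker's
inequality the distance is at most $\eps$. As $K$ is part of $Z$, the
proposition follows.
\end{proof}

\section{Simulation of the decryption algorithm}
\label{sec:Simulation}

From now on $d>k$. Let $L \ge 1$ be a polynomial bound on the number of labels
in the queries and answers of $\Eval$, and let $Q$ be a polynomial bound on the
number of lookups of $\Enc$. These depend only on the scheme.

An entry $(h,a)$ {\em settles} the inverse lookup of $h$ and, if $a \ne \bot$,
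the forward lookup of $a$ in the group of $h$. When a lookup is answered from a
table in which several entries settle it, we use the first in some fixed order.
We may assume that $\Dec$ never makes a lookup settled by its own earlier
lookups. By stopping it if necessary, we may also assume that it respects its
bounds on lookups, and returns an element of the codomain of $f$, whatever
answers it receives.

A {\em program} consists of the following data:
\begin{itemize}
\item a deterministic algorithm $D$, obtained by fixing the input and the
random bits of $\Dec$;
\item maps $\psi_1,\ldots,\psi_d$ from $\{0,1\}^n$ to tables;
\item a set $\cH$ of at most $L$ labels and, for each $h \in \cH$, a function
\[ \ell_h=\ell_{h,1}+\cdots+\ell_{h,d}:(\{0,1\}^n)^d \to \FF_p, \]
where $\ell_{h,j}$ does not depend on the $j$-th argument;
\item a default answer for every possible lookup.
\end{itemize}
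The output of the program on $x=(x_1,\ldots,x_d)$ is the output of $D$ when
each lookup is answered
\begin{enumerate}
\item[(a)] from the first of $\psi_1(x_1),\ldots,\psi_d(x_d)$ that settles it;
\item[(b)] failing that, from the table $\{(h,\ell_h(x)) \mid h \in \cH\}$;
\item[(c)] failing that, by its default answer.
\end{enumerate}
We call $x$ {\em regular} if $\ell_h(x) \ne \ell_{h'}(x)$ whenever
$h,h' \in \cH$ are distinct labels of the same group.

\begin{prop} \label{prop:Program}
Suppose that the scheme has accuracy $\alpha$ for $\mu$, let $\eps$ be inverse
polynomial and let $\lambda$ be sufficiently large. There is a random program
such that, for $X$ drawn independently from $\mu$, the output on $X$ is $f(X)$
with probability at least $\alpha-\eps$, and $X$ is regular with probability at
least $1-\eps$.
\end{prop}

We prepare the proof with some facts about the basic experiment. A {\em fresh
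answer} to a forward lookup is a uniformly random label of the relevant group.
A fresh answer to an inverse lookup takes each value in $\FF_p$ with
probability $2^{-m}$, and is $\bot$ otherwise. Given the history of an
algorithm that has revealed $B$ entries, the injections are uniform among those
consistent with these entries. The answer to an unsettled lookup is then at
distance at most $B/2^m$ from a fresh answer. Indeed, if we extend each
injection to a random bijection from a set of size $2^m$ containing $\FF_p$,
then a new image or preimage is uniform outside a set of at most $B$ points.
Hence, in an experiment with polynomially many lookups, giving fresh answers to
unsettled lookups changes the law of the outcome by a negligible amount. We
regard each operation of $\Eval$ as inverse lookups of its arguments, followed
by one forward lookup if they are all valid.

Let $\cH$ be the set of valid labels in the queries and answers of $\Eval$.
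Call $e \in \cH$ a {\em source} if it first occurs there as an argument, and
introduce an indeterminate $Y_e$ for each source. Put $P_e:=Y_e$. For any other
$h \in \cH$, define $P_h$ by applying the operation that first returned $h$ to
the polynomials of its arguments. By induction, if $h$ belongs to the group
$v$, then $\deg P_h \le \deg v \le k$, and
\begin{equation} \label{eq:Logs}
\log h=P_h\bigl((\log e)_{e \text{ a source}}\bigr).
\end{equation}
The set $\cH$, the sources and the polynomials $P_h$ are determined by $V$.

The evaluator may use a valid label which nobody has looked up before, for
instance by guessing it. The first lemma deals with such sources. Let
$\zeta=(\zeta_e)$ be a family of independent uniform elements of $\FF_p$,
indexed by all labels and independent of the experiment. For a source $e$, put
$y_e:=\log e$ if $e$ occurs in $T:=T_0 \cup \cdots \cup T_d$, and
$y_e:=\zeta_e$ otherwise.

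\begin{lm} \label{lm:Sources}
The distance between $(K,V,U,(\log e)_e)$ and $(K,V,U,(y_e)_e)$, where $e$
ranges over the sources, is negligible.
\end{lm}

\begin{proof}
Condition on the history of steps (1) and (2). At a negligible cost, we may
serve $\Eval$ from a list of entries which starts as $T$ and is extended by
fresh answers. The logarithm given to a source $e$ outside $T$ is then a new
uniform element of $\FF_p$, and we may take it to be $\zeta_e$.

Compare this with a symbolic run, which uses the same random choices of labels
and of validity, but gives such a source the logarithm $Y_e$. Its list holds
polynomials of degree at most $k$, and a forward lookup is settled only by an
identical polynomial. The symbolic run is independent of $\zeta$. The two runs
produce the same view unless two distinct polynomials on the symbolic list
agree at $\zeta$. By the Schwartz--Zippel lemma this has probability at most
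$k/p$ for each of polynomially many pairs, which is negligible in total.

So $(K,V,U,(\log e)_e)$ is at negligible distance from the tuple
$(K,V,U,(y_e)_e)$ formed with the symbolic view. In particular, the real and
symbolic versions of $(K,V,U)$ are at negligible distance. Since $(y_e)_e$ is a
function of $(K,V,U)$ and the independent family $\zeta$, we may replace the
symbolic view by the real one.
\end{proof}

\begin{lm} \label{lm:Shared}
The probability that some entry outside $T_0$ lies in two of the tables
$T_1,\ldots,T_d$ is at most $d^2Q/S$.
\end{lm}

\begin{proof}
Condition on the groups and on the run of $\Gen$, so that all encryptions are
independent. For an entry $\tau$, let $\pi_j(\tau)$ be the probability that
$\tau \in T_j$. For $i \ne j$, the probability that $T_i \cap T_j$ is not
contained in $T_0$ is at most
\[ \sum_\tau \pi_i(\tau)\pi_j(\tau)(1-\pi_j(\tau))^S
\le \frac1S \sum_\tau \pi_i(\tau) \le \frac QS. \qedhere \]
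\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Program}]
Take $S:=\lceil 3d^2Q/\eps \rceil$, and run $\Dec$ at the end of the basic
experiment. Its input is determined by $(K,V)$, and it returns $f(X)$ with
probability $\alpha$. Let $T_\bot$ be the table of entries $(h,\bot)$ for the
invalid labels queried by $\Eval$; it is determined by $V$. The entries
revealed before $\Dec$ starts are precisely those of
\[ T \cup T_\bot \cup \{(h,\log h) \mid h \in \cH\}. \]
Choose an independent fresh answer as the default for each lookup. At a
negligible cost, we may answer the lookups of $\Dec$ by the rules (a)--(c),
with $T_0 \cup T_\bot \cup T_j$ in place of $\psi_j(x_j)$ and $\log h$ in place
of $\ell_h(x)$. Note that distinct labels in $\cH$ of the same group have
distinct logarithms.

We next replace these logarithms by expressions of the required form. For a
source $e$, put $\tilde y_e:=a$ if $T_0$ contains an entry $(e,a)$ with
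$a \in \FF_p$. Otherwise put
\[ \tilde y_e:=\zeta_e+\sum_{j=1}^d y_{e,j}, \qquad
y_{e,j}:=\begin{cases} a-\zeta_e & \text{if } (e,a) \in T_j
\text{ with } a \in \FF_p,\\ 0 & \text{if there is no such entry.}
\end{cases} \]
Outside the event in Lemma~\ref{lm:Shared} we have $\tilde y_e=y_e$ for all
sources. By \eqref{eq:Logs} and Lemma~\ref{lm:Sources}, replacing every
$\log h$ by $P_h(\tilde y)$ changes the joint law of $(K,V,U)$ and these values
by at most $\eps/3$ plus a negligible amount.

For fixed $(K,V,\zeta)$, each $\tilde y_e$ is a sum of terms that depend on at
most one of $T_1,\ldots,T_d$. Expanding $P_h(\tilde y)$ gives a sum of terms
that depend on at most $k<d$ of these tables. Assigning each term to a table on
which it does not depend, we write $P_h(\tilde y)$ as a sum of $d$ functions,
the $j$-th of which does not depend on $T_j$.

Finally, apply Proposition~\ref{prop:Decoupling} with $\eps/3$ to replace each
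$(X_j,T_j)$ by $(X'_j,\phi_j(X'_j))$. Put
$\psi_j(x_j):=T_0 \cup T_\bot \cup \phi_j(x_j)$, and let $\ell_h(x)$ be the
value of $P_h(\tilde y)$ when $T_j=\phi_j(x_j)$ for all $j$. Together with the
input and random bits of $\Dec$ and the default answers, these data form a
program which is independent of $X'$. The replacements have changed the
probabilities of a correct output and of regularity by at most $2\eps/3$ plus a
negligible amount.
\end{proof}

\section{A search protocol and proof of Theorem~\ref{thm:Protocol}}
\label{sec:Search}

Two players can easily carry out rule (a), and rule (b) for an inverse lookup.
For a forward lookup they have to solve $\ell_h(x)=a$ for $h$. The following
lemma shows that this is cheap when their inputs are independent and two
solutions rarely occur together.

\begin{lm} \label{lm:Search}
Let $X_1,X_2$ be independent random variables with finite ranges, held by two
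players. Let $|\cH| \le L$, let $A_h,B_h$ for $h \in \cH$ be functions with
values in $\FF_p$, and let $a \in \FF_p$. Suppose that the set
\[ \Sigma:=\{h \in \cH \mid A_h(X_1)+B_h(X_2)=a\} \]
has more than one element with probability at most $\beta$. Then for
$0<\delta \le 1/2$ there is a deterministic protocol which always exchanges
$O(\log_2^2(L/\delta))$ bits and which outputs $\Sigma$ except with probability
at most $L\delta+(L/\delta)^2\sqrt\beta$.
\end{lm}

\begin{proof}
We define a graph whose vertices are the pairs $(h,c) \in \cH \times \FF_p$
with $\PP(A_h(X_1)=c) \ge \delta$. There are at most $L/\delta$ of them. For a
vertex $u=(h,c)$, let $E_u$ be the event $A_h(X_1)=c$ and let $F_u$ be the
event $B_h(X_2)=a-c$. Join two distinct vertices $u,u'$ if
$\PP(E_u \cap E_{u'})>\sqrt\beta$. Adjacent vertices have different first
coordinates, so by independence
\[ \PP(E_u \cap E_{u'})\,\PP(F_u \cap F_{u'}) \le \PP(|\Sigma| \ge 2)
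\le \beta, \]
and hence $\PP(F_u \cap F_{u'}) \le \sqrt\beta$. By a union bound over pairs of
vertices, except with probability $(L/\delta)^2\sqrt\beta$ the set
$C_1:=\{u \mid E_u \text{ holds}\}$ is a clique and the set
$C_2:=\{u \mid F_u \text{ holds}\}$ is independent. The first player knows
$C_1$ and the second knows $C_2$.

Every vertex in $C_1 \cap C_2$ gives an element of $\Sigma$. Conversely, an
element $h \in \Sigma$ gives a vertex in $C_1 \cap C_2$ unless $(h,a-B_h(X_2))$
is not a vertex. Conditioning on $X_2$, we see that for each $h$ the
probability that $h \in \Sigma$ and this pair is not a vertex is at most
$\delta$.

It remains to find the intersection of a clique $C_1$ and an independent set
$C_2$, for which we recall the protocol from \cite{Yan91}. If $C_1$ contains a
vertex adjacent to at most half of the vertices, then the first player names
it, and the second says whether it lies in $C_2$. If it does not, they restrict
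the graph to its neighbours. If $C_1$ has no such vertex but $C_2$ contains a
vertex adjacent to more than half of the vertices, then the second player names
it, and unless it lies in $C_1$ they restrict the graph to the other vertices
not adjacent to it. If neither player can name a vertex, then the sets are
disjoint. Each round preserves $C_1 \cap C_2$ and at least halves the graph,
which gives the bound on the communication.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Protocol}]
Here $k=1$ and $d=2$, and we may assume that $q$ is polynomial. Put
$\delta:=\eps/(3(q+1)L)$, and choose an inverse polynomial $\eps' \le \eps/3$
with $q(L/\delta)^2\sqrt{\eps'} \le \eps/3$. Apply
Proposition~\ref{prop:Program} with $\eps'$.

Fix one value of the random program, and let $\beta$ be the probability that
$X$ is not regular for it. Each $\ell_h$ has the form $A_h(x_1)+B_h(x_2)$. Both
players run $D$. At each lookup, player $j$ announces the answer given by
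$\psi_j(x_j)$, or says that there is none; this takes $m+1$ bits each. Suppose
that neither table settles the lookup. For the inverse lookup of a label
$h \in \cH$, the players announce $A_h(x_1)$ and $B_h(x_2)$, and for the
inverse lookup of any other label they use the default. For the forward lookup
of $a$, observe that the inputs consistent with the transcript so far form a
rectangle, so that $X_1$ and $X_2$ are independent conditionally on this
transcript. The players run the protocol of Lemma~\ref{lm:Search} for this
conditional law. They answer with the label that it finds, or with the default
if it finds none. On transcripts of probability zero they stop.

Since $L/\delta$ is polynomial and $m \ge \lambda$, a search takes at most $2m$
bits for large $\lambda$. So each lookup takes at most $4m+2 \le 5m$ bits.

The protocol returns the output of the program unless some search fails. Fix
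$i \le q$, and consider the transcripts $\tau$ after which a search is started
for the $i$-th lookup. These are disjoint events. If $\beta_\tau$ is the
probability that $X$ is not regular given $\tau$, then
$\sum_\tau \PP(\tau)\beta_\tau \le \beta$, and so
$\sum_\tau \PP(\tau)\sqrt{\beta_\tau} \le \sqrt\beta$ by the Cauchy--Schwarz
inequality. The probability that some search fails is therefore at most
\[ q\bigl(L\delta+(L/\delta)^2\sqrt\beta\bigr). \]
Now average over the program. As $\EE\sqrt\beta \le \sqrt{\eps'}$, the average
of this bound is at most $2\eps/3$. Hence for some program the protocol
computes $f$ with probability at least $\alpha-\eps'-2\eps/3 \ge \alpha-\eps$.
\end{proof}

\section{A discrepancy bound and proof of Theorem~\ref{thm:Main}}
\label{sec:Discrepancy}

A {\em cylinder intersection} in $(\{0,1\}^n)^d$ is a set
$C_1 \cap \cdots \cap C_d$ in which membership of $C_j$ does not depend on the
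$j$-th argument. For $d=2$ these are the rectangles. Put
$\theta:=2\pi\lfloor t/2 \rfloor/t \in [2\pi/3,\pi]$, and let $\chi$ be the
character $z \mapsto e^{\mathrm{i}\theta z}$ of $\ZZ/t\ZZ$. For $t=2$ the next
lemma is the bound of \cite{BNS92}, and their argument works for any modulus.

\begin{lm} \label{lm:Discrepancy}
If $X$ is uniform and $C$ is a cylinder intersection, then
\[ \bigl|\EE\, \chi(\IP_d(X))1_C(X)\bigr| \le 2^{-n/4^d}. \]
\end{lm}

\begin{proof}
Let $X'$ be an independent copy of $X$. Apply the Cauchy--Schwarz inequality
$d$ times, where the $j$-th application duplicates the $j$-th argument and
removes the factors coming from $C_j$. This bounds the $2^d$-th power of the
left-hand side by
\[ \EE\,\chi\Bigl(\sum_{i=1}^n \prod_{j=1}^d (X_{j,i}-X'_{j,i})\Bigr), \]
where $X_{j,i}$ now denotes the $i$-th bit of $X_j$. The $n$ products are
independent. Each is nonzero with probability $2^{-d}$, and is then equally
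likely to be $1$ or $-1$. So the expectation equals
$(1-2^{-d}(1-\cos\theta))^n \le (1-2^{-d})^n \le 2^{-n/2^d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Theorem~\ref{thm:Protocol} with $\eps=1/24$ gives a protocol whose output
$\Pi(X)$ equals $\IP_2(X)$ with probability at least $5/8$. Its transcripts
partition the inputs into at most $2^{5qm}$ rectangles, on each of which $\Pi$
is constant. By Lemma~\ref{lm:Discrepancy},
\[ \frac14=\frac58-\frac38 \le \operatorname{Re} \EE\,\chi(\IP_2(X)-\Pi(X))
\le 2^{5qm-n/16}. \]
Thus $5qm \ge n/16-2$.
\end{proof}

\begin{rem} \label{rem:Sharp}
For $t=2$, the masking technique of \cite{CF15,BCF17} gives a scheme that uses
only group operations and decrypts with $O(1+n/m)$ of them. The secret key
consists of random $w,u \in \FF_p$ and the labels
$\sigma(0),\ldots,\sigma(3n)$. To encrypt $x \in \{0,1\}^n$, choose a random
$s \in \FF_p$, and form a mask $a \in \{0,1\}^n$ from the first
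$\lfloor m/2 \rfloor$ bits of each of $\sigma(u+s+1),\sigma(u+s+2),\ldots$.
Output $s$, the vector $\tilde x:=x \oplus a$, and ElGamal encryptions
$(\sigma(r_i),\sigma(wr_i+x_i))$ of the bits of $x$. If a second vector $y$ has
mask $b$, then
\[ \langle x,y \rangle \equiv \langle a,b \rangle+
\bigl(\langle \tilde x,\tilde y \rangle+\langle \tilde x,y \rangle
+\langle x,\tilde y \rangle\bigr) \pmod 2. \]
The bracket is an integer between $0$ and $3n$, and is an affine function of
$(x,y)$ with public coefficients. The evaluator outputs an ElGamal encryption
of it and the two values of $s$. The decryptor recovers the bracket with one
operation, and recomputes $a$ and $b$.

Security follows by a symbolic run as in Lemma~\ref{lm:Sources}, with $w$, $u$
and the $r_i$ of all ciphertexts as further indeterminates. The polynomials
$1$, $u$, $r_i$ and $wr_i+x_i$ are linearly independent whatever the
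plaintexts. Except with negligible probability, the labels used in the masks
belong to distinct elements, and the adversary does not guess the hidden half
of any of them. As long as this is so, the masks are uniform and the symbolic
view does not depend on the plaintexts.

The evaluated ciphertext has only $4m$ bits. So in the generality of
Theorem~\ref{thm:Main} it is the cost of decryption that must grow with $n$,
while the length of the evaluated ciphertext need not.
\end{rem}

\section{Deduction of the bound for multilinear maps}
\label{sec:Multilinear}

For $d \ge 3$, conditioning on a cylinder intersection destroys independence,
and we have no substitute for Lemma~\ref{lm:Search}. We expand forward lookups
as signed sums instead. The resulting function can be large on inputs that are
not regular, and this is where we use the bound on the number of forward
lookups.

\begin{proof}[Proof of Theorem~\ref{thm:Multilinear}]
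Put $d:=k+1$, let the constant $r$ bound the number of forward lookups, and put
$B:=(2L+1)^r$. Since $B$ is polynomial, we may apply
Proposition~\ref{prop:Program} with $\eps:=1/(12(B+3))$. Fix a program, and
write $\Pi(x)$ for its output.

To each possible lookup we attach a list of terms $\pm 1_C$, where $C$ is a
cylinder intersection, and we tag each term with an answer. The result of
consulting $\psi_1(x_1)$ does not depend on $x_2$, and the result of consulting
$\psi_2(x_2),\ldots,\psi_d(x_d)$ in turn does not depend on $x_1$. These two
results partition the inputs into at most $2^{2m+2}$ cylinder intersections.
On all parts but one, say $C_0$, rule (a) gives a constant answer, and we list
their indicators with these answers as tags. For $C_0$ there are three cases.

For the inverse lookup of a label outside $\cH$, we list $1_{C_0}$ with the
default answer. For the inverse lookup of $h \in \cH$, we split $C_0$ according
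to the values of $\ell_{h,1},\ldots,\ell_{h,d}$ into at most $2^{dm}$ cylinder
intersections, and tag each with the value of $\ell_h$ on it. For the forward
lookup of $a$ in the group $v$, and each $h \in \cH$ of that group, we split
$C_0 \cap \{\ell_h=a\}$ in the same way. We list each part twice, once with
sign $+$ and tag $h$, and once with sign $-$ and the default answer. We also
list $1_{C_0}$ with the default answer.

For large $\lambda$, each list has at most
$2^{2m+2}+2L \cdot 2^{dm} \le 2^{(d+1)m}$ terms. At a regular input, the terms
tagged with the answer given by (a)--(c) add up to $1$, and the terms with any
other given tag add up to $0$. At an arbitrary input, exactly one term is
nonzero for an inverse lookup, and at most $2L+1$ are for a forward lookup.

Consider all ways of running $D$ in which, at each lookup, we choose a term
from its list and give the tag as the answer. For each of them, multiply the
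chosen terms together and multiply by $\overline{\chi}$ of the output. Let
$\Phi$ be the sum of all these products. Cylinder intersections are closed
under intersection, so $\Phi$ is a linear combination of at most $2^{(d+1)mq}$
of their indicators, with coefficients of modulus $1$. By induction on the
number of remaining lookups, $\Phi(x)=\overline{\chi}(\Pi(x))$ for regular $x$,
and $|\Phi(x)| \le B$ for all $x$.

Taking expectations over both the program and the uniform input $X$, we get
\[ \operatorname{Re} \EE\,\chi(\IP_d(X))\Phi(X)
\ge 2\Bigl(\frac23-\eps\Bigr)-1-(B+1)\eps=\frac14. \]
By Lemma~\ref{lm:Discrepancy}, the left-hand side is at most
$2^{(d+1)mq-n/4^d}$. Hence $(d+1)mq \ge 4^{-d}n-2$, which is the stated bound.
\end{proof}

\end{document}
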